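\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,23cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{conventions}[theorem]{Conventions}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\GG}{\mathbb G}
\newcommand{\KK}{\mathbb K}\newcommand{\kk}{\Bbbk}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}\newcommand{\fm}{\mathfrak m}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\dv}{div}
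\DeclareMathOperator{\NE}{NE}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Closed mirror symmetry from minimal models]{From minimal models to closed
mirror symmetry:\\ Mirrors of all maximally degenerate Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every maximally unipotent degeneration of projective Calabi--Yau
manifolds a projective Calabi--Yau variety with canonical singularities whose
periods solve the quantum differential equations of the general fiber. For
Calabi--Yau threefolds the two systems of equations coincide, and the Yukawa
coupling of the mirror is the generating function of the genus zero
Gromov--Witten invariants. Neither a toric description nor a smooth minimal model
is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

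Candelas, de la Ossa, Green and Parkes \cite{CdGP} predicted that rational curves
on a Calabi--Yau manifold are counted by the periods of a second Calabi--Yau
variety. For toric complete intersections this was confirmed by computing both
sides \cite{Giv,LLY}. Since \cite{Mor}, the only hypothesis expected to matter has
been the existence of a maximally unipotent degeneration. From such a degeneration
Gross and Siebert \cite{GS1,GS2} construct a candidate mirror, a deformation of the
Stanley--Reisner scheme of the dual complex. Van Garrel and Siebert \cite{vGS}
have shown how a period of this candidate yields the closed invariants of
$K_{\PP^2}$, and they raise the prospect of a similar result for intrinsic mirror
pairs in general. For a compact Calabi--Yau manifold there are three things to
decide.
\begin{enumerate}
\item[(A)] Does the Stanley--Reisner scheme deform to a true Calabi--Yau variety,
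rather than to a uniruled one with log canonical singularities?
\item[(B)] Do the periods of the deformation satisfy the quantum differential
equations?
\item[(C)] Do they determine the closed invariants?
\end{enumerate}
We answer these questions for arbitrary maximal degenerations, using an orbifold
variant of the intrinsic mirror construction.

Let $S$ be a smooth affine complex curve, and let $s\in\cO(S)$ have a simple zero
at a point $0$ and no other zero. Let $X^\circ\to S\setminus\{0\}$ be smooth and
projective with connected fibers of dimension $n\ge1$ and $K_{X^\circ}\sim0$, and
let $X$ be a fiber. We assume throughout that the degeneration is \emph{maximal}:
the monodromy on $H^n(X)$ has a Jordan block of size $n+1$. After a finite base
change and shrinking $S$, there is a $\QQ$-factorial dlt minimal model $Z\to S$
with simplicial dual complex $\Delta$, see \S\ref{SS:models}. In general $Z$ is
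singular. Let $\NE(Z)$ be the monoid of numerical classes of effective curves in
fibers, $\Lambda=\CC[[\NE(Z)]]$ the Novikov ring and $\KK$ its fraction field.

\begin{maintheorem}\label{Thm:A}
There is a flat graded $\Lambda$-algebra $R$ deforming the Stanley--Reisner ring of
$\Delta$ such that $Y=\Proj R_\KK$ is a geometrically integral projective $n$-fold
with canonical singularities and $K_Y\sim0$.
\end{maintheorem}

The ring is constructed in Theorem~\ref{Thm:series}, and Theorem~\ref{Thm:A} is
proved in \S\ref{Sec:canonical}. The construction also provides a volume form
$\Omega_Y$.

A divisor $H$ on $Z$ defines a derivation $\delta_Hq^\beta=(H\cdot\beta)q^\beta$ of
$\KK$. It acts on $H^{\rm ev}(X)\otimes\KK$ by the quantum connection
$\delta_H+H\star$, and on $H^n_{\rm dR}(\widetilde Y/\KK)$ by the Gauss--Manin
connection $\nabla_H$, where $\widetilde Y\to Y$ is a resolution. In the ring of
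differential operators $\KK\langle\delta_H\rangle$, let $\cI_X$ be the annihilator
of $1\in H^0(X)$ and $\cI_Y$ the annihilator of $[\Omega_Y]$. These are the quantum
differential ideal and the Picard--Fuchs ideal. Let $\mathsf H\subset H^*(X,\CC)$ be
the subalgebra generated by the divisors of $Z$.

\begin{maintheorem}\label{Thm:B}
We have $\cI_X\subset\cI_Y$, and $\int_{\widetilde Y}\Omega_Y\cup
\nabla_H^n\Omega_Y\neq0$ for every ample $H$. If $\mathsf H$ is closed under the
quantum product and satisfies Poincar\'e duality, then $\cI_X=\cI_Y$, and there is
$C\in\CC^*$ with
\[
 \int_{\widetilde Y}\Omega_Y\cup\nabla_{H_1}\cdots\nabla_{H_n}\Omega_Y
 =C\int_XH_1\star\cdots\star H_n
\]
for all divisors $H_1,\dots,H_n$.
\end{maintheorem}

No mirror map intervenes. If $n=3$ and $h^{2,0}(X)=0$, then $\mathsf H=H^{\rm ev}(X)$
after a finite base change. Writing $N_\beta$ for the genus zero Gromov--Witten
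invariants, we obtain the following answer to (C).

\begin{maintheorem}\label{Thm:C}
Let $X$ be a Calabi--Yau threefold with $h^{2,0}(X)=0$ that has a maximal
degeneration. Then there is a Calabi--Yau threefold $Y$ with canonical singularities
over a Novikov field whose Picard--Fuchs ideal is the quantum differential ideal of
$X$, and
\[
 C^{-1}\int_{\widetilde Y}\Omega_Y\cup\nabla_{H_1}\nabla_{H_2}\nabla_{H_3}\Omega_Y
 =\int_XH_1H_2H_3+\sum_{\beta\neq0}(H_1\cdot\beta)(H_2\cdot\beta)(H_3\cdot\beta)
 N_\beta q^\beta .
\]
\end{maintheorem}

We do not identify integral structures or compare Hodge numbers. Nor do we prove
that $R$, which depends on auxiliary choices, equals the ring defined by punctured
invariants in \cite{GS1}.

The use of root stacks in place of punctured curves is due to Tseng and You
\cite{TY}, and the two theories are compared after blowing up in \cite{BNR,Joh1}.
Reading the quantum connection as a module over a Weyl algebra is the idea of
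Pomerleano and Seidel \cite{PS}, who treat smooth anticanonical divisors in monotone
symplectic manifolds. Earlier results on periods in the Gross--Siebert program
include canonical coordinates \cite{RS}, the pair $(\PP^2,E)$ \cite{vGRS}, and
quantum periods of Fano varieties \cite{Joh2}. In the compact case, \cite{GPS}
derives Hodge-theoretic from homological mirror symmetry, and \cite{Gro} outlines an
approach that starts from a Lagrangian torus fibration. For surfaces, question (A)
is close to the smoothing theorem of \cite{GHK}. Our solution uses the
two-dimensional base familiar from S-completeness and filtrations by lc places, for
which see \cite{BL}, and it follows the dual complex through a minimal model program
as in \cite{dFKX}.

\medskip
Section~\ref{Sec:models} is birational geometry. It shows that a non-constant
piecewise linear function on $\Delta$ cannot be concave for the affine structures of
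all minimal models, and it joins two minimal models by a cobordism. In
\S\ref{Sec:ring} we extract from the quantum cohomology of root stacks a Laurent
series $\Omega$. Its annihilator defines $R$, and quantum differential operators
turn it into a sum of derivatives. Section~\ref{Sec:form} recognizes $\Omega$ as a
volume form. In \S\ref{Sec:canonical}, a non-canonical singularity of $Y$ produces
a concave function on $\Delta$. The mirror of a cobordism transports this function
to other minimal models, which contradicts \S\ref{Sec:models}.
Section~\ref{Sec:periods} proves Theorem~\ref{Thm:B}.

\begin{conventions}\label{Conv}
An lc place is a divisorial valuation of log discrepancy zero. We use the minimal
model program of \cite{BCHM}. For schemes of finite type over $A=\kk[[t]]$, with
$\kk$ algebraically closed of characteristic zero, we use resolution of
singularities and two further results.
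\begin{enumerate}
\item The relative log canonical ring of a klt pair with respect to a projective
birational morphism is finitely generated \cite[Thm.~B]{LM}.
\item Let $T$ be normal and flat over $A$ with reduced special fiber $T_0$, and let
$\Gamma\ge0$ be horizontal with $K_T+\Gamma$ Cartier. Then $(T,\Gamma+T_0)$ is lc
near $T_0$ if and only if the normalization of $T_0$, with the different, is lc. In
this case $(T_0,\Gamma|_{T_0})$ is slc, and in particular $T_0$ is $S_2$. See
\cite{Kaw} and \cite[Thm.~2.3]{Kol2}. The passage from curves to $A$ is by spreading
out $T$ with a log resolution and Greenberg approximation, as in \cite[\S2]{NXY}.
\end{enumerate}
\end{conventions}

\section{Models, cobordisms and concave functions}\label{Sec:models}

\subsection{Models}\label{SS:models}

Put $S_1=S$ and $S_2=\Spec\cO(S)[s_1,s_2]/(s_1s_2-s)$. Let $\theta_1$ be a volume
form on $X^\circ$ and $\theta_2=\theta_1\wedge\dlog s_1$. For $l=1,2$, a
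\emph{model over $S_l$} is a projective morphism $Z\to S_l$ extending
$X^\circ\times\GG_m^{l-1}$ with the following properties. For
$D=\dv(s)_{\rm red}=D_1+\dots+D_N$, the pair $(Z,D)$ is $\QQ$-factorial and dlt,
$\dv\theta_l=-D$, and each stratum $Z_\tau=\bigcap_{i\in\tau}D_i$ is irreducible or
empty. The sets $\tau$ with $Z_\tau\neq\emptyset$ form a simplicial complex
$\Delta$. We call its faces of codimension zero and one \emph{facets} and
\emph{ridges}. Let $B\subset\RR^N$ be the union of the cones
$\sum_{i\in\tau}\RR_{\ge0}e_i$. The \emph{heights} are the linear functions
$h(e_i)=\ord_{D_i}s$ and, for $l=2$, $h_k(e_i)=\ord_{D_i}s_k$.

Every sequence of star subdivisions of $B$ is realized by a model. To see this, blow
up the corresponding strata in a log resolution that is an isomorphism over the snc
locus, and run the minimal model program over $Z$. This does not change $Z$ away from
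those strata. The same operation makes the dual complex of a $\QQ$-factorial dlt pair
simplicial. Hence, by semistable reduction and \cite[\S1]{NXY}, models over $S_1$
exist after a finite base change, for a suitable $\theta_1$ that we now fix.

The set $B(\ZZ)$ of lattice points is the set of non-negative integer multiples of lc
places. So $B$, with its integral piecewise linear structure, is independent of the
model. If $B_1$ is this space for $l=1$, then for $l=2$ the toroidal base change
$Z\times_SS_2$ shows that
\begin{equation}\label{Eqn:product}
 B=\{(p,a,b)\in B_1\times\RR_{\ge0}^2\mid h(p)=a+b\},\qquad h_1=a,\quad h_2=b .
\end{equation}
The valuation $(p,a,b)$ is $\GG_m$-invariant, with value $p(f)+ka$ on $fs_1^k$.

\begin{lemma}\label{Lem:pseudo}
$\Delta$ is an orientable pseudomanifold of dimension $\dim Z-1$ whose faces of
codimension at least two have connected links. It is closed if $l=1$. If $l=2$, its
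boundary consists of the disjoint closed pseudomanifolds $\{h_1=0\}$ and $\{h_2=0\}$.
For an interior ridge $\rho$, the stratum $Z_\rho$ is a $\PP^1$ contained in the snc
locus of $(Z,D)$.
\end{lemma}

\begin{proof}
For $l=1$ see \cite[Thm.~4.2.4]{NX}. The links are the dual complexes of the strata,
and are connected by \cite[\S4.4]{Kol1}. The residues of $\theta_1$ give an
orientation. These properties are invariant under piecewise linear homeomorphisms,
so the case $l=2$ follows from \eqref{Eqn:product}. The last assertion is
\cite[Thm.~4.5]{NXY}, see also \cite[\S1.2]{GS2}.
\end{proof}

\subsection{Cobordisms}

A \emph{cobordism} between models $Z'$, $Z''$ over $S_1$ is a model over $S_2$ that
restricts to $Z'\times\GG_m$ over $s_2\neq0$ and to $Z''\times\GG_m$ over $s_1\neq0$.

\begin{lemma}\label{Lem:cobordism}
If $Z'$ and $Z''$ carry ample $\QQ$-divisors that agree on $X^\circ$, there is a
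cobordism between them.
\end{lemma}

\begin{proof}
Glue $Z'\times\GG_m$ and $Z''\times\GG_m$ to a variety $U$ over $S_2\setminus\{0\}$,
with a relatively ample $\QQ$-divisor $M$. The components of $\dv(s)$ on $U$ are lc
places of the lc pair $Z'\times_SS_2$. Choose a $\QQ$-factorial dlt modification
$Z_1$ of this pair on which they appear. Over $S_2\setminus\{0\}$ the map
$Z_1\dashrightarrow U$ is a birational contraction. Let $M_1$ be the closure of the
pullback of $M$. It is big, and $(Z_1,\dv(s)_{\rm red}-\epsilon\dv(s))$ is klt with
trivial log canonical class. So $M_1$ has an ample model \cite{BCHM}, which is lc and
extends $U$. Take a $\QQ$-factorial dlt modification of it that is an isomorphism
over $U$, and subdivide all cones belonging to strata over the origin.
\end{proof}

The action of $\GG_m$ on a cobordism is regular. Indeed, it fixes all lc places, so it
acts by isomorphisms in codimension one, and it preserves the class of an ample
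divisor.

\subsection{Concave functions}

A \emph{PL function} on $B$ is continuous, homogeneous, and linear with rational
coefficients on the cones of some rational subdivision. Let $\rho$ be an interior
ridge with adjacent facets $\rho\cup\{a\}$ and $\rho\cup\{b\}$. Near a general point
of the cone of $\rho$, a PL function $F$ is given on the two sides by linear forms
$\ell_a,\ell_b$. We call $F$ \emph{concave for $Z$} if it is concave on each cone and
\begin{equation}\label{Eqn:concave}
 \ell_a(e_a)+\ell_b(e_b)+\sum_{i\in\rho}(D_i\cdot Z_\rho)\,\ell_a(e_i)\le0
\end{equation}
at all such points. If $F$ is linear on each cone, we identify it with the divisor
$\sum F(e_i)D_i$, and \eqref{Eqn:concave} reads $F\cdot Z_\rho\le0$.

\begin{lemma}\label{Lem:vertical}
A function that is concave for a cobordism is concave on each segment
$p=\mathrm{const}$ in \eqref{Eqn:product}.
\end{lemma}

\begin{proof}
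By continuity we may take a general segment. In the cone of a facet $\sigma$, its
direction is the vector $\xi_\sigma$ of $\GG_m$-weights of the local equations of the
$D_i$ at the point $Z_\sigma$. Suppose the segment crosses $\rho$ from
$\sigma=\rho\cup\{a\}$ to $\sigma'=\rho\cup\{b\}$. The relation between the degree and
the two weights of an equivariant line bundle on $Z_\rho\simeq\PP^1$ gives
$\xi_{\sigma'}-\xi_\sigma=\mu\big(e_a+e_b+\sum_{i\in\rho}(D_i\cdot Z_\rho)e_i\big)$ with
$\mu>0$. So the slope changes by $\mu$ times the left-hand side of
\eqref{Eqn:concave}.
\end{proof}

\begin{proposition}\label{Prop:MMP}
Let $Z$ be a model over $S_1$ and let $F\ge0$ be a PL function that is not a multiple of
$h$. Then there is a model $Z''$, cobordant to $Z$, for which $F$ is not concave.
\end{proposition}

\begin{proof}
Let $\omega$ be ample on $Z$. Apply star subdivisions until $F$ is linear on each
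cone, and then a barycentric subdivision, so that the dual complex is a flag complex.
The new model has an ample $\QQ$-divisor $\omega_1$ that agrees with $\omega$ on
$X^\circ$. Run the minimal model program with scaling of $\omega_1$ for the klt
boundary $D-\epsilon F-\epsilon\dv(s)$. All contracted curves have positive
intersection with $F$, so they lie in the central fiber. As long as the exceptional
locus contains no stratum, the step is a flip and is an isomorphism at the generic
points of all lc centers. It then produces a model with the same dual complex.

Not all steps are of this kind. Otherwise $-F$ would be a limit of movable classes.
But if $F(e_i)/h(e_i)$ is minimal and a neighbor of $i$ has a larger value, then
$F|_{D_i}$ is $\QQ$-linearly equivalent to a non-zero effective divisor, so $-F|_{D_i}$ is
not pseudo-effective.

Let $\pi$ be the first contraction whose exceptional locus contains a stratum, and
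let $Z''$ be its source. Some $\omega_1-\lambda F$ is nef on $Z''$. Adding a small
ample divisor, and perturbing $\omega$ accordingly, shows by
Lemma~\ref{Lem:cobordism} that $Z''$ is cobordant to $Z$. It remains to find a
one-dimensional stratum contracted by $\pi$.

Some point stratum $o$ lies on a contracted curve. Let $P$ be a minimal stratum that
contains a contracted curve $C\ni o$, and suppose $\dim P\ge2$. The $\dim P$ boundary
divisors of $P$ through $o$ contain no contracted curve through $o$. So they are
positive on $C$, hence $\pi$-ample, and the fiber of $\pi|_P$ has dimension one at
$o$. Also, $P$ has rational singularities and $\omega_P\simeq\cO_P(-\partial P)$,
where $\partial P$ is the union of the smaller strata.

If $\pi|_P$ is generically finite, then $R^1\pi_*\omega_P=0$ by
Grauert--Riemenschneider, so $\pi_*\cO_P\to\pi_*\cO_{\partial P}$ is surjective. The
point $o$ is isolated in its fiber in $\partial P$, and $T_o\partial P=T_oP$. Hence $P$
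has local coordinates at $o$ that are regular along $C$. They are constant on $C$,
which is absurd.

Otherwise $\pi|_P$ has relative dimension one. By adjunction, a component of a
general fiber has intersection number at most two with $\partial P$. So $P$ is a
surface, and the two boundary curves through $o$ are the only horizontal ones. Every
other component of the cycle $\partial P$ is contracted, and therefore meets both.
The cycle thus has length at most three, which is impossible in a flag complex.
\end{proof}

\section{The mirror ring from the quantum cohomology of root stacks}\label{Sec:ring}

\subsection{A Laurent series and its annihilator}

Let $Z$ be a model over $S_l$. Write $\fm\subset\Lambda=\CC[[\NE(Z)]]$ for the maximal
ideal, $D\cdot\beta=(D_i\cdot\beta)_i$, $x_\sigma=\prod_{i\in\sigma}x_i$, and
$\dlog x=dx/(x_1\cdots x_N)$ with $dx=dx_1\wedge\dots\wedge dx_N$. Put
\[
 \cB=\QQ[x_1^{\pm1},\dots,x_N^{\pm1}]\,dx\ \big/\
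 \big\langle x^u\dlog x\ \big|\ \{i\mid u_i>0\}\notin\Delta\big\rangle .
\]
The $x_i$ act on $\cB$, and so do the $\partial_i=\partial/\partial x_i$, applied to the
coefficient of $dx$. We give $x^u\dlog x$ the heights of $u$. For a facet $\sigma$, the
localization $\cB_\sigma=\cB[x_\sigma^{-1}]$ has as a basis the $x^u\dlog x$ with
$u_i\le0$ for all $i\notin\sigma$. The map $\cB\to\prod_\sigma\cB_\sigma$ is injective.

\begin{lemma}\label{Lem:support}
Let $\eta\in\cB$ be annihilated in each $\cB_\sigma$ by $(x_i\mid i\notin\sigma)^{k+1}$,
and let $x^u\dlog x$ occur in $\eta$. If $l=1$, then $u_i\ge-k$ for all $i$. If $l=2$,
$k=0$ and $u$ has non-negative heights, then $u\in B(\ZZ)$.
\end{lemma}

\begin{proof}
Suppose $u_i<-k$. Then $i$ belongs to every facet containing
$\tau=\{i'\mid u_{i'}>0\}$. This cannot happen in a closed pseudomanifold. So $l=2$,
and $\tau$ lies in a boundary component, say $\{h_2=0\}$. For the same reason $i$ is
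not a vertex of this component. Hence $h_2(u)<0$.
\end{proof}

\begin{theorem}\label{Thm:series}
To each model, together with a resolution as in \S\ref{SS:module}, one can attach a
series
\[
 \Omega=\sum_\beta\Omega_\beta\,q^\beta x^{-D\cdot\beta}\dlog x
 \in\cB\,\widehat\otimes\,\Lambda,\qquad\Omega_0=1,
\]
with annihilator $I\subset\Lambda[x]$ and $R=\Lambda[x]/I$, such that the following
hold.
\begin{enumerate}
\item[(a)] $R$ is free with basis $x^p$, $p\in B(\ZZ)$, and $R/\fm R$ is the
Stanley--Reisner ring of $\Delta$.
\item[(b)] Let $\omega$ be ample, let $\rho$ be an interior ridge with adjacent
vertices $a,b$, and put $\beta=[Z_\rho]$. There are $\gamma\neq0$, a lattice point $p$
in the cone of $\rho$, and $\vartheta_a,\vartheta_b\in R$ reducing to $x^px_a$,
$x^px_b$, such that
$\vartheta_a\vartheta_b\equiv\gamma q^\beta x^{2p+e_a+e_b-D\cdot\beta}$ modulo terms of
$\omega$-degree greater than $\omega\cdot\beta$.
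\item[(c)] Let $l=1$, and let $L\in\cI_X$ have coefficients in $\QQ[[\NE(X)]]$. Then
$L\Omega=\sum_i\partial_i\eta_i$ for homogeneous
$\eta_i\in\cB\,\widehat\otimes\,\Lambda$ annihilated by a power of $I$.
\item[(d)] If $Z$ is a cobordism, its resolution can be chosen so that the subrings
$\{h_2=0\}$ and $\{h_1=0\}$ of $R$ are the base changes of the rings of $Z'$ and $Z''$.
\end{enumerate}
\end{theorem}

The proof takes up the rest of this section.

\subsection{The quantum module}\label{SS:module}

Let $\widetilde Z\to Z$ be a log resolution obtained by blowing up an ideal cosupported
in the non-snc locus, and write $\dv(s)=\sum_{i=1}^Mm_iD_i$ on $\widetilde Z$. Call the
indices $i\le N$ \emph{good} and the exceptional ones \emph{bad}. Then
$K_{\widetilde Z}+\sum D_i\sim\sum_{i\text{ bad}}a_iD_i$. A curve class is \emph{good} if
its intersection with every bad divisor is zero. Good classes inject into $N_1(Z)$.

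Subtracting a small bad divisor from the pullback of an ample $\omega$ gives an ample
class on $\widetilde Z$. Fix $j$, and let $\Lambda_j$ be the quotient of
$\QQ[\NE(\widetilde Z)]$ by the monomials of degree greater than $j$. It is
finite-dimensional, and we again write $\fm$ for its maximal ideal. The good classes
span a subring $\Lambda_j^{\rm g}$. Let $r$ be a large multiple of all $m_i$, and put
$r_i=r/m_i$. Below, \emph{bounded} means bounded independently of $r$.

Consider the root stack of $\widetilde Z$ of order $r_i$ along each $D_i$, restricted
to a small ball around the origin of $S_l$. Its even rational Chen--Ruan cohomology is
\[
 \cH=\bigoplus_{v\in\prod\ZZ/r_i}H^{\rm ev}\Big(\bigcap_{v_i\neq0}D_i\Big).
\]
Let $\one_v$ be the unit of the sector $v$. The evaluation maps are proper, so the genus
zero theory of \cite{AGV} defines the quantum product $\star_c$ at the point
$\sum_{i=1}^Mc_i\one_{e_i}$. It commutes with restriction to open subsets of the base.
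Put
\[
 Q=\cH\otimes\Lambda_j[c_1,\dots,c_M,z],\qquad
 x_i=z\frac{\partial}{\partial c_i}+\one_{e_i}\star_c,\qquad
 \nabla_H=\delta_H+z^{-1}H\star_c .
\]
The $x_i$ and $\nabla_H$ commute by flatness of the quantum connection, and
$[x_i,c_i]=z$. Two gradings are respected, a \emph{degree} in $\QQ$ and a
\emph{weight} in $\prod\ZZ/r_i$:
\[
\begin{array}{c|ccccc}
 &\alpha\in H^{2k}\text{ in sector }v&x_i&c_i&z&q^\beta\\ \hline
 \text{degree}&k+\sum v_i/r_i&1/r_i&1-1/r_i&1&-\sum a_iD_i\cdot\beta\\
 \text{weight}&v&e_i&-e_i&0&(D_i\cdot\beta)_{i\le M}
\end{array}
\]
Here $0\le v_i<r_i$. The degree of $q^\beta$ is the first Chern number, because
$\sum D_i/r_i=\dv(s)/r$. Since $\deg c_i\ge1/2$, the product is polynomial in $c$.

Let $\cD$ be the $\Lambda_j$-algebra generated by $z$, all $c_i$ and the good $x_i$,
subject to the above commutation rules. Let $\cH'\subset\cH$ be spanned by the classes
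with $k>0$ and the sectors having a non-zero bad entry. Put $Q_0=Q/\fm Q$.

\begin{lemma}\label{Lem:classical}
We have $Q=\cD\cdot1+\cD\cH'$, and $x_\sigma\cH'\subset\fm Q$ for each facet $\sigma$.
There are $W=\sum_{i\le N}\gamma_ix_i^{r_i}$ and a $\cD$-linear map
\[
 \Phi\colon Q_0\to\cB[z^{\pm1}]e^{W/z},\qquad\Phi(1)=e^{W/z}\dlog x,
\]
that annihilates $\cH'$ and $H\cup Q_0$ for every divisor $H$. On the target, $c_i$ acts
as $-z\partial_i$ if $i$ is good and as zero if $i$ is bad.
\end{lemma}

\begin{proof}
Modulo $(c,z,\fm)$ the $x_i$ act by the Chen--Ruan product, for which
$x^v\cdot1=\one_v$. The first claim follows from Nakayama's lemma. Only constant maps
contribute to $Q_0$. For $\alpha\in\cH'$, the element $x_\sigma\alpha\in Q_0$ is a sum of
iterated correlators, each containing all insertions $\one_{e_i}$, $i\in\sigma$. The
corresponding moduli spaces lie over the point $Z_\sigma$, on which $\alpha$ vanishes.
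This proves the second claim.

Restriction to a polydisc around $Z_\sigma$ maps $Q_0$ to a $\cD$-module $Q_\sigma$ that
is generated by $1$ and is free of rank $\prod_{i\in\sigma}r_i$ over $\QQ[c,z]$. In
$Q_\sigma$ we have $x_i\cdot1=0$ for $i\notin\sigma$. For $i\in\sigma$ and $k>0$, the class
$x_i^k\cdot1$ vanishes away from $D_i$. Together with the two gradings this gives
$x_i^k\cdot1=\one_{ke_i}$ for $k<r_i$, and
\[
 x_i^{r_i}\cdot1=\gamma_i'\,c_ix_i\cdot1 .
\]
Up to a non-zero factor, $\gamma_i'$ is the degree of the obstruction line bundle on the
space of four-pointed rational curves in $B\mu_{r_i}\subset[\CC/\mu_{r_i}]$ with
monodromies $(1,1,-1,-1)$. By the Riemann--Roch formula of \cite{Chi}, it is a non-zero
multiple of $3B_2(0)-4B_2(1/r_i)+B_2(2/r_i)=2/r_i$, where $B_2$ is the Bernoulli
polynomial.

These relations present $Q_\sigma$, since the cyclic module they define is spanned over
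$\QQ[c,z]$ by $\prod_{i\in\sigma}r_i$ elements. They are satisfied by $e^{W/z}\dlog x$ for
$\gamma_i=-1/(r_i\gamma_i')$. We obtain a map
$Q_0\to\prod_\sigma\cB_\sigma[z^{\pm1}]e^{W/z}$ that annihilates $\cH'$ and $H\cup Q_0$. By
the first claim its image is generated by $e^{W/z}\dlog x$, so it lies in
$\cB[z^{\pm1}]e^{W/z}$.
\end{proof}

Let $H_0$ be ample on $\widetilde Z$. Since $H_0\cup$ is nilpotent, there is a unique
$\Lambda_j[c,z^{\pm1}]$-linear automorphism $\Sigma\equiv\mathrm{id}\pmod\fm$ of
$Q[z^{-1}]$ that conjugates $\nabla_{H_0}$ into $\delta_{H_0}+z^{-1}H_0\cup$. For the same
reason, a $\Lambda_j$-linear operator commuting with the latter is independent of $q$.
Hence $\Sigma$ commutes with the $x_i$ and conjugates every $\nabla_H$ into
$\delta_H+z^{-1}H\cup$.

For $m\in Q[z^{-1}]$ and $u\in\ZZ^N$, define $\Psi_u(m)\in\cB\otimes\Lambda_j^{\rm g}$ as
follows. Set $z=1$ in $\Phi(\Sigma m)$, expand the exponential, and keep the terms
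$q^\beta x^{u-D\cdot\beta}\dlog x$ with $\beta$ good. Then $\Psi_u(c_im)=0$ for bad $i$,
while for good $i$
\begin{equation}\label{Eqn:Psi}
 \Psi_u(x_im)=x_i\Psi_{u-e_i}(m),\quad\Psi_u(c_im)=-\partial_i\Psi_{u+e_i}(m),\quad
 \Psi_u(\nabla_Hm)=\delta_H\Psi_u(m).
\end{equation}
Put $\Omega^{(r)}=\Psi_0(1)$. Its coefficients do not depend on $j$ or $\omega$.

\subsection{Localization at a facet}

Bad divisors contribute Novikov variables of negative degree, so the elements of small
degree in $Q$ need not be polynomials in the $x_i$ applied to $1$. This defect disappears
after inverting $x_\sigma$.

\begin{lemma}\label{Lem:local}
Fix $k\ge0$. There is a bounded $e$ such that every homogeneous $m\in Q$ of degree at most
$k+\frac12$ satisfies $x_\sigma^em=P\cdot1$, with $P\in\cD$ homogeneous and of bounded
order in $c$. If $m\in\fm Q$, one can take $P\in\fm\cD$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:classical}, $m=P_0\cdot1+\sum P_\alpha\alpha$ with homogeneous
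$\alpha\in\cH'$. The $P$'s have bounded order in $c$, because the degrees of the $q^\beta$
are bounded, $\deg c_i\ge\frac12$, and the other generators have non-negative degree. The
same applies to the elements $x_\sigma\alpha$, now with operators in $\fm\cD$. Since
$x_\sigma^{e+|a|}c^a\in\cD x_\sigma^e$, induction on $\nu$ gives bounded $e_\nu$ with
$x_\sigma^{e_\nu}\cH'\subset\fm\cD\cdot1+\fm^\nu Q$. Finally, $\fm$ is nilpotent.
\end{proof}

Write $P$ as a sum of monomials $q^\beta z^ic^ax^b$, and assume that the bad entries of the
weight of $m$ vanish. Monomials containing a bad $c_i$ are annihilated by all $\Psi_u$,
and we discard them. In the others, $D_i\cdot\beta\equiv0\pmod{r_i}$ for bad $i$. For large
$r$ this means that $\beta$ is good, so $\deg q^\beta=0$. Comparing degrees gives
\begin{equation}\label{Eqn:order}
 |a|\le k,\qquad\text{and no monomial remains if }\deg m\le-\tfrac12 .
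\end{equation}
If $r\deg m$ is bounded, the remaining part of $P$ is a polynomial in $x$ of bounded
degree. If moreover the weight of $m$ is represented by a bounded vector, congruences of
weights are equalities. This polynomial is then homogeneous for the $\ZZ^N$-grading in
which $x_i$ has degree $e_i$ and $q^\beta$ has degree $D\cdot\beta$.

Apply this to $m=x_\sigma x_i\cdot1\in\fm Q$ for good $i\notin\sigma$. We obtain
$\ZZ^N$-homogeneous polynomials $x_\sigma^{e+1}x_i-f_i$, with
$f_i\in\fm\Lambda_j^{\rm g}[x]$, that annihilate all $\Psi_u(1)$. Let $I_\sigma$ be the ideal
they generate in $\Lambda_j^{\rm g}[x][x_\sigma^{-1}]$. The quotient is the ring of Laurent
polynomials in the $x_i$, $i\in\sigma$. It acts faithfully on
$\Omega^{(r)}\equiv\dlog x$, so $I_\sigma$ is the annihilator of $\Omega^{(r)}$ in
$\cB_\sigma\otimes\Lambda_j^{\rm g}$.

Let $\cB^{(k)}\subset\cB\otimes\Lambda_j^{\rm g}$ consist of the elements annihilated by
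$I_\sigma^{k+1}$ in every localization. By \eqref{Eqn:Psi} and \eqref{Eqn:order},
\begin{equation}\label{Eqn:pole}
 \Psi_u(m)\in\cB^{(k)}\quad\text{if $\deg m\le k+\tfrac12$ and the bad weights of $m$ vanish.}
\end{equation}
Lemma~\ref{Lem:support} applies to the coefficients of lowest $\omega$-degree of an element
of $\cB^{(k)}$. By induction on this degree, it has two consequences.
\begin{enumerate}
\item[(i)] An element of $\cB^{(0)}$ with non-negative heights is a unique
$\Lambda_j^{\rm g}$-combination of the $x^p\Omega^{(r)}$, $p\in B(\ZZ)$.
\item[(ii)] If $l=1$, then $\cB^{(k)}$ vanishes in heights below $-k\sum m_i$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{Thm:series}}

Fix once and for all a ring homomorphism $\lim\colon\prod_{\nu\ge1}\QQ\to\CC$ that
annihilates the sequences of finite support. One exists because the residue fields of this
product have characteristic zero and cardinality at most that of $\CC$. It maps eventually
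non-zero sequences to non-zero numbers. Put $\Omega=\lim_\nu\Omega^{(\nu!)}$,
coefficient by coefficient. Each identity below involves finitely many monomials at each
order in $q$, independently of $r$. It therefore suffices to prove it for fixed $j$ and
large $r$.

\smallskip\noindent(a) By (i), each $x^a\Omega^{(r)}$ is a combination of the
$x^p\Omega^{(r)}$ of the same heights. These relations pass to the limit, and the
$x^p\Omega$ are independent because their reductions are. In particular, the limit
relations generate $I$.

\smallskip\noindent(b) Take $j=\omega\cdot Z_\rho$. For bounded $v\in B(\ZZ)$,
\eqref{Eqn:pole} and (i) give $\Psi_v(\one_v)=\vartheta(v)\Omega^{(r)}$ with
$\vartheta(v)\equiv x^v$. We claim that
\begin{equation}\label{Eqn:mult}
 \vartheta(v)\vartheta(v')\Omega^{(r)}=\Psi_{v+v'}(\one_v\star_0\one_{v'}).
\end{equation}
By Lemma~\ref{Lem:local}, $x_\sigma^e\one_v\equiv f\cdot1$ and
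$x_\sigma^e\one_{v'}\equiv f'\cdot1$ modulo the bad $c_i$, for polynomials $f,f'$ in $x$.
The quotient $Q/(c,z)Q$ is the small quantum ring, so
$x_\sigma^{2e}(\one_v\star_0\one_{v'})-ff'\cdot1$ has the form $zm_0+\sum c_im_i$. The $m_i$
have degree close to $-1$, and \eqref{Eqn:order} proves the claim.

Now put $p=p_0\sum_{i\in\rho}e_i$, with $p_0$ larger than all $|D_i\cdot\beta|$ occurring in
$\Lambda_j$, and $v=p+e_a$, $v'=p+e_b$. Consider a stable map contributing to
$\one_v\star_0\one_{v'}$, and a component $C$ on the chain that joins the two inputs. Let
$i\in\rho$. At the special point of $C$ in the direction of the output, the monodromy around
$D_i$ is $D_i\cdot\beta'-p_0$ or $D_i\cdot\beta'-2p_0$, where $\beta'$ is the class of the
subcurve on the side of $C$. So the age is close to one. If $C$ did not map into $D_i$,
then $D_i\cdot C$ would be at least $r_i$ times this age, which is impossible for large $r$.

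Thus the chain maps to $Z_\rho$, and it joins the two point strata. By the choice of $j$,
its class is $\beta=[Z_\rho]$ and there is no other non-constant component. If the output
maps to a general point, the coarse curve maps isomorphically to $Z_\rho$. Such twisted maps
exist, because the degree of each $\cO(D_i/r_i)$ is congruent to the sum of its ages. They
are unobstructed, because for $i\in\rho$ the pushforward of this bundle to the coarse curve
has degree $-1$. Hence $\one_v\star_0\one_{v'}=\gamma q^\beta\one_{v+v'-D\cdot\beta}$ with
$\gamma>0$, and \eqref{Eqn:mult} gives (b).

\smallskip\noindent(c) Let $L$ have order $k$. Then $m=z^kL(\nabla)1\in Q$ has degree $k$
and weight zero, and $\Psi_0(m)=L\Omega^{(r)}$. Moreover, $m$ lies in the kernel $Q'$ of
restriction to a smooth fiber, which is stable under all $x_i$. By the Clemens--Schmid
sequence, $Q'$ is generated over $\Lambda_j[c,z]$ by the twisted sectors and the Gysin images
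of the $H^{\rm ev}(D_i)$.

Modulo $cQ'$, an element of weight zero in $Q'$ is a sum of terms $z^aq^\beta\kappa$, with
$\kappa$ such a generator in the sector $(-D_i\cdot\beta)_{i\le M}$. Since
$\sum m_iD_i\cdot\beta=0$, either $D_i\cdot\beta>0$ for some $i$, or the sector is untwisted
and $\kappa$ is a Gysin image from some $D_i$. In both cases $\kappa$ is a Chen--Ruan product
$\one_{e_i}^b\kappa'$, with $\kappa'$ in a twisted sector and $b=r_i-1-D_i\cdot\beta$. As
$x_i^b\kappa'\equiv\kappa$ modulo $(c,z,\fm)Q'$, induction gives a homogeneous expression
\[
 m=\sum_ic_i\,m'_i+\sum z^aq^\beta x_i^b\kappa' .
\]

Each term of the second sum is annihilated by $\Psi_0$. If $i$ is bad, the $i$-th weight of
$x_i^{\lfloor b/2\rfloor}\kappa'$ differs from $r_i/2$ by a bounded amount. The monomials of
$P$ in Lemma~\ref{Lem:local} have bounded bad weights, so $P=0$. Hence $x_i^b\kappa'$ is
annihilated by a power of every $x_\sigma$, and $\Psi_0$ vanishes on the term. If $i$ is
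good, the term is mapped to $x_i^b\Psi_{-be_i}(q^\beta\kappa')$. By \eqref{Eqn:pole} the
last factor lies in $\cB^{(k)}$. Its height $-bm_i$ differs from $-r$ by a bounded amount, so
it vanishes by (ii).

Therefore $L\Omega^{(r)}=\sum_{i\le N}\partial_i\eta_i$ with
$\eta_i=-\Psi_{e_i}(m'_i)\in\cB^{(k)}$. The relations found in (a) belong to every
$I_\sigma$, so any product of $k+1$ of them annihilates $\eta_i$. Both statements pass to the
limit.

\smallskip\noindent(d) Extend the ideals defining the resolutions of $Z'$ and $Z''$ to $Z$,
and resolve further over the origin. Restriction to a neighborhood of a point with $s_1=0$,
$s_2\neq0$, followed by setting $c_i=0$ for the divisors that miss it, maps $Q$ to the
quantum module of $Z'$. This map commutes with $\Sigma$ by uniqueness. Under $\Phi$ it
corresponds to keeping the terms $x^u\dlog x$ with $u$ supported on the vertices of $Z'$,
as one checks on $\cH'$ and on the elements $c^ax^b\cdot1$. So the series of $Z'$ is this
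part of $\Omega$. Hence a relation in $R$ among the variables of $Z'$ holds in the ring of
$Z'$. Both rings have the same basis, which proves (d) for $Z'$. The case of $Z''$ is
symmetric.\qed

\section{The volume form}\label{Sec:form}

Let $\omega$ be an integral ample class, and let $\kk$ be an algebraically closed field
containing the field $\CC(y^\beta)$ of rational functions with exponents in $N_1(Z)$. Put
$A=\kk[[t]]$ and $K=\kk((t))$. We embed $\Lambda$ in $A$ by
$q^\beta\mapsto y^\beta t^{\omega\cdot\beta}$. Let $\cV=\Spec R_A$, with special fiber $V_0$
and generic fiber $V$. Put $\Gamma=0$ if $l=1$. If $l=2$, let $\Gamma$ be the sum of the two
divisors defined by the ideals $\{h_1>0\}$ and $\{h_2>0\}$.

\begin{proposition}\label{Prop:form}
The scheme $\cV$ is normal, and $V$ is geometrically normal and integral. The series
$\Omega$ is the expansion of a rational form of top degree on $V$, which has heights zero and
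is defined over $\KK$. As a relative form on $\cV$ it has divisor $-\Gamma$. The pair
$(\cV,\Gamma+V_0)$ is lc.
\end{proposition}

\begin{proof}
Every non-empty homogeneous closed subset of $\cV$ meets $V_0$, so it suffices to work near
$V_0$. By Lemma~\ref{Lem:pseudo}, $V_0$ is reduced and $S_2$. In codimension one it is
singular only along the interior ridges. There Theorem~\ref{Thm:series}(b) gives the local
equation $\vartheta_a\vartheta_b=t^{\omega\cdot Z_\rho}\cdot\text{unit}$. Serre's criterion
shows that $\cV$ is normal, also after finite extensions of $A$. Since $V$ is a cone, it is
geometrically connected.

Let $d$ be the codimension of $\cV$ in $\mathbb A^N_A$ and $\mathcal C=H^d_I(A[x])\,dx$. The
annihilator of $I$ in $\mathcal C$ is the dualizing module of $R_A$. If $I_0$ is the
Stanley--Reisner ideal, reduction modulo $t^j$ maps $\mathcal C$ to
$H^d_{I_0}(\kk[x])\,dx\otimes A/t^j$. Let $\tau$ be a facet or an interior ridge. After
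inverting $x_\tau$, the ideal $I_0$ is generated by variables and at most one product
$x_ax_b$, and the \v Cech complex identifies $H^d_{I_0}(\kk[x])\,dx$ with
$\cB_\kk[x_\tau^{-1}]$. An orientation of $\Delta$ makes the signs of these identifications
compatible. The facets containing a given face are connected through ridges. So we obtain an
\emph{expansion} map
\[
 \varepsilon\colon\mathcal C\longrightarrow\cB_\kk[[t]]
\]
that commutes with $x_i$, $\partial_i$ and the derivations of $\kk$. It is injective on the
dualizing module, since $\cV$ is integral.

By Lemma~\ref{Lem:support} and induction on the order in $t$, a homogeneous element of
$\cB_\kk[[t]]$ annihilated by $I$ lies in $R_A\Omega$, provided its heights are non-negative
when $l=2$. In particular, $\bigwedge_{i\in\sigma}dx_i$ has expansion $f\Omega$ with
$f\neq0$. This expansion has coefficients in $\Lambda$, so $f\in R$. We identify $\Omega$ with
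the form $f^{-1}\bigwedge_{i\in\sigma}dx_i$.

On the open set $x_\tau\neq0$, the scheme $\cV$ modulo $t^j$ is a local complete
intersection. There $\Omega$ is a section of its dualizing sheaf for all $j$, and a generator
for $j=1$. So the rational form has neither zeros nor poles at these points of $V_0$. Now let
$\rho\subset\{h_2=0\}$ be a boundary ridge with facet $\sigma=\rho\cup\{a\}$. Then
$\Omega=g\bigwedge_{i\in\sigma}\dlog x_i$ with $g\equiv1$ a series in the $x_i$,
$i\in\sigma$. As $h_2(g)=0$, it does not involve $x_a$, so $\Omega$ has a simple pole along
$\Gamma$. These points cover $V_0$ outside codimension two, and hence $\dv\Omega=-\Gamma$.

Thus $\Omega\wedge\dlog t$ trivializes $K_\cV+\Gamma+V_0$. Its residue on each component of
$V_0$ is the toric volume form. Conventions~\ref{Conv}(2) shows that the pair is lc.
\end{proof}

Let $l=1$. Contraction with the Euler field turns $\Omega$ into a rational $n$-form $\Omega_Y$
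on $Y=\Proj R_\KK$. If a divisor over $Y$ has log discrepancy $a\in\ZZ$ for $\Omega_Y$, then its
preimage over the cone has log discrepancy a positive integer multiple of $a$. So $a\ge0$
always, and $a=1$ for divisors on $Y$. Hence \emph{$Y$ is normal and lc, and $\Omega_Y$
trivializes $K_Y$.}

\section{Canonical singularities}\label{Sec:canonical}

\subsection{Concave functions from lc places}

We keep the notation of \S\ref{Sec:form}, for $l=1$ or $2$.

\begin{proposition}\label{Prop:concave}
Let $\fa\subset R_K$ be a homogeneous ideal whose zero set has codimension at least two and
contains all lc centers of $(V,\Gamma)$ of codimension at least two. Assume that its Rees
valuations $w$ are lc places, and put $\nu=\min_ww/w(\fa)$. Then there is a PL function $F$,
concave for $Z$, such that for all $\lambda$ the reduction modulo $t$ of
$\{f\in R_A\mid\nu(f)\ge\lambda\}$ is spanned by the $x^p$ with $F(p)\ge\lambda$.
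\end{proposition}

\begin{proof}
Rescale $\nu$ by a common multiple of the $w(\fa)$, and put
$J_m=\{f\in R_A\mid\nu(f)\ge m\}$.

\emph{Finite generation.} Take a log resolution $\mathcal W$ of $(\cV,\Gamma+V_0)$ and of
$\fa$ that separates the components of $\Gamma$. Let $\Theta$ be the sum of the lc places on
$\mathcal W$ plus half the sum of the other exceptional divisors. Then
$K_{\mathcal W}+\Theta\sim_\QQ P$, with $P\ge0$ supported on the latter. Let
$G=\sum w(\fa)E_w$, summed over the horizontal exceptional lc places. All its coefficients are
positive. By prime avoidance there is a rational function $g$ whose polar divisor on
$\mathcal W$ is the strict transform of $\Gamma$. For $0<\epsilon'\ll\epsilon\ll1$, the
boundary $\Theta-\epsilon G-\epsilon\dv(t)+\epsilon'\dv(g)$ is klt, with log canonical class
$P-\epsilon G$. By Conventions~\ref{Conv}(1), $\bigoplus J_m$ is finitely generated.

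\emph{The reduction is monomial.} The scheme
$T=\Spec\bigoplus_{m\in\ZZ}J_m\zeta^{-m}$ is normal and birational over
$\cV\times\mathbb A^1_\zeta$. The divisor of $\zeta$ on $T$ is reduced. Its components are the
monomial extensions of the rescaled $w$, which are lc places for
$\Omega\wedge\dlog t\wedge\dlog\zeta$. So $(T,\Gamma+\dv(\zeta)+\dv(t))$ is lc.

Since $\nu(t)=0$, the special fiber is the reduced scheme
$T_0=\Spec\bigoplus\overline J_m\zeta^{-m}$, where $\overline J_m$ is the reduction of $J_m$. By
Conventions~\ref{Conv}(2), $T_0$ is $S_2$ and $\{\zeta=0\}\subset T_0$ is generically reduced,
hence reduced. It follows that $f\in\overline J_m$ if and only if $f\zeta^{-m}$ is regular on the
normalization of $T_0$. The component of the normalization belonging to a facet $\sigma$ is
affine, and is $\mathbb A^\sigma\times\GG_m$ where $\zeta\neq0$. By adjunction, the toric volume
form has a pole along each component of $\{\zeta=0\}$, so these components are toric valuations.

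Hence $\overline J_m$ is spanned by monomials, and on the cone of $\sigma$ the toric conditions
read $F_\sigma(p)\ge m$ for a concave PL function $F_\sigma$. The cone
$\{(p,m)\mid m\le F_\sigma(p)\}$ is spanned by the monomials of $T_0$ supported on $\sigma$, and
its part over a face is spanned by those supported on that face. So the $F_\sigma$ glue to a PL
function $F$. It is integer-valued on $B(\ZZ)$ because $\{\zeta=0\}$ is reduced.

\emph{Concavity across a ridge.} Let $\rho$ be an interior ridge and $p$ a general lattice point
of its cone, with linear forms $\ell_a,\ell_b$ as in \eqref{Eqn:concave}. Put
$\bar x_i=x_i\zeta^{-\ell_a(e_i)}$ for $i\in\rho\cup\{a\}$, and
$\bar x_b=x_b\zeta^{-\ell_b(e_b)}$. After inverting $x^p\zeta^{-F(p)}$, the scheme $T_0$ is the
node $\bar x_a\bar x_b=0$ over the ring $\kk[\zeta,\bar x_i^{\pm1}\mid i\in\rho]$. Modulo any
power of $t$, its flat deformation $T$ therefore has an equation $\bar x_a\bar x_b=g$, for
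suitable lifts of the coordinates. Here $g$ is a polynomial in $t$ over that ring, and its
lowest non-zero coefficient does not depend on the lifts.

We compute this coefficient where $\zeta\neq0$, by Theorem~\ref{Thm:series}(b). It is a non-zero
constant times a monomial in the $\bar x_i$, $i\in\rho$, times $\zeta^{-\kappa}$, where $\kappa$ is
the left-hand side of \eqref{Eqn:concave}. Since it is regular at $\zeta=0$, we have
$\kappa\le0$.
\end{proof}

\subsection{The mirror of a cobordism}

For a cobordism, let $R_{a,b}\subset R_K$ be the part with $(h_1,h_2)=(a,b)$.

\begin{lemma}\label{Lem:bundle}
The mirrors of $Z'$ and $Z''$ are isomorphic over $K$ to the same variety $Y_K$, with numerically
equivalent ample $\QQ$-divisors $L',L''$ given by the gradings. For sufficiently divisible
$a,b$ we have $R_{a,b}=H^0(Y_K,aL'+bL'')$.
\end{lemma}

\begin{proof}
For sufficiently divisible $k$, choose a smooth projective model of the field of fractions of
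heights zero on which the linear systems $R_{k,0}$ and $R_{0,k}$ are free, with divisors $M'$,
$M''$. Since $R_K$ is normal, $R_{ka,kb}\supset H^0(aM'+bM'')$, with equality if $ab=0$. By
\eqref{Eqn:product} and Theorem~\ref{Thm:series}(a), $\dim R_{a,b}$ depends only on $a+b$. So
$M'$ and $M''$ are big with the same volume, and $(M'+M'')^n\le2^n(M')^n$. This is the equality
case of the Khovanskii--Teissier inequalities, in which nef and big classes are proportional
\cite[Thm.~D]{BFJ}. Hence $M'\equiv M''$, and the two divisors have the same ample model. By
Theorem~\ref{Thm:series}(d), it is the mirror of both $Z'$ and $Z''$.

On a higher model, the moving part of $R_{ka,kb}$ exceeds $aM'+bM''$ by an effective divisor and
has the same volume. The same equality case shows that this effective divisor is numerically
trivial, hence zero.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:A}}

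By \S\ref{Sec:form} it remains to show that $Y$ is canonical. Suppose it is not, and let
$Y^c\to Y$ be the canonical modification. Since $K_Y\sim0$ and $Y$ is lc, we have
$K_{Y^c}=-E$ with $E\neq0$ reduced and $-E$ relatively ample. The components of $E$ are lc
places, and their images cover all lc centers. Let $L$ be the ample $\QQ$-divisor of $Y$ given
by the grading, and fix a rational $\epsilon>0$ with $L-\epsilon E$ ample.

Let $R$ be the ring of $Z$, or of a cobordism starting at $Z$. By Lemma~\ref{Lem:bundle}, $V$ is
finite over the contraction of the zero section in a sum of $l$ line bundles over $Y_K$. The form
$\Omega$ is the product of the logarithmic volume form of the fibers and an $n$-form on $Y_K$,
which has no zeros or poles by the argument at the end of \S\ref{Sec:form}. Hence every lc center
of codimension at least two is the vertex or lies over an lc center of $Y_K$. For sufficiently
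divisible $k$, let $\fa$ be generated by the sections of $k(L-\epsilon E)$, and for $l=2$ also by
those of $k(L''-\epsilon E)$. On the pullback of the bundle to $Y^c$, it becomes
$\cO(-k\epsilon E)$ times the ideal of the zero section. So $\fa$ satisfies the hypotheses of
Proposition~\ref{Prop:concave}. After rescaling, the associated function is given on homogeneous
elements of sufficiently divisible heights by
\begin{equation}\label{Eqn:nu}
 \nu(f)=\min\{\ord_Ef,\ \epsilon h(f)\},
\end{equation}
where $\ord_E$ is the minimum over the components of $E$.

For $Z$ itself we obtain a PL function $F$ on $B_1$. Normalize the measure on the slice
$\{h=1\}\subset B_1$ to have total mass $L^n$. Counting lattice points gives
\begin{equation}\label{Eqn:dist}
 0\le F\le\epsilon,\qquad\operatorname{vol}\{F\ge\lambda\}=(L-\lambda E)^n
 \quad\text{for }0<\lambda<\epsilon
\end{equation}
on this slice. The right-hand side is strictly decreasing, so $F$ is not a multiple of $h$.

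The function $F$ does not depend on $\omega$. Indeed, the subspaces $\{\nu\ge\lambda\}$ in each
degree are defined over $\KK$, so we may take their Pl\"ucker coordinates in $\Lambda$. The
$t$-adic orders of these coordinates are locally rational piecewise linear functions of $\omega$.
For every rational ample $\omega$ the reduction is a coordinate subspace, so a unique coordinate
has minimal order. If this coordinate changed along a rational segment, there would be a tie at a
rational point.

By Proposition~\ref{Prop:MMP} there is a cobordism from $Z$ to a model $Z''$ for which $F$ is not
concave. Choose an ample class on the cobordism and restrict it to $Z$ and $Z''$. The curve
classes of $Z$ and $Z''$ inject into those of the cobordism, because divisors extend. We may
therefore use the same field $K$ for all three. The function \eqref{Eqn:nu} gives a concave
function on the cone \eqref{Eqn:product}. Write its restriction to $h=1$ as $F_\theta(p)$, with
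$\theta=h_2\in[0,1]$. By Theorem~\ref{Thm:series}(d), $F_0=F$, and $F_1$ is the function attached
to $Z''$. In particular, $F_1$ is concave for $Z''$.

Since $L\equiv L''$, the lattice point count shows that every $F_\theta$ satisfies
\eqref{Eqn:dist}. So $\int F_\theta$ and $\int F_\theta^2$ do not depend on $\theta$. By
Lemma~\ref{Lem:vertical}, $F_\theta\ge(1-\theta)F_0+\theta F_1$. Constancy of the first integral
forces equality, and constancy of the second then forces $F_0=F_1$. Thus $F$ is concave for $Z''$,
a contradiction.\qed

\section{Periods and Yukawa couplings}\label{Sec:periods}

We now prove Theorem~\ref{Thm:B}, and with it Theorem~\ref{Thm:C}. Let $l=1$. Extend the
$\delta_H$ to $\kk$, and to $K$ with $\delta_Ht=0$.

\begin{proposition}
$\cI_X\subset\cI_Y$.
\end{proposition}

\begin{proof}
By linear algebra, $\cI_X$ is spanned over $\KK$ by operators $L$ as in
Theorem~\ref{Thm:series}(c). Let $\mathcal M\subset\cB_\kk[[t]]$ be spanned by the homogeneous
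elements annihilated by a power of $I$. The expansion map
$\varepsilon\colon\mathcal C_K\to\mathcal M_K$ is a morphism of algebraic $D$-modules on
$\mathbb A^N_K$ supported on $V$. By the proof of Proposition~\ref{Prop:form}, it is an isomorphism
on the annihilators of $I$, both of which equal $R_K\Omega$. By Kashiwara's equivalence, it becomes
an isomorphism after inverting any homogeneous $f$ for which $V_f$ is smooth. Hence $L\Omega$
vanishes in
\[
 \mathcal C_K[f^{-1}]\Big/\sum\partial_i\,\mathcal C_K[f^{-1}]=H^{n+1}_{\rm dR}(V_f/K),
\]
on which $\delta_H$ acts by the Gauss--Manin connection. Choose $f$ with
$V_f\simeq U\times\GG_m$ for a dense open set $U\subset\widetilde Y_K$. By the K\"unneth formula,
$L[\Omega_Y]$ lies in the kernel $\mathcal N$ of
$H^n_{\rm dR}(\widetilde Y_K)\to H^n_{\rm dR}(U)$. Here $\Omega_Y$ is regular on $\widetilde Y$ by
Theorem~\ref{Thm:A}.

The subspace $\mathcal N$ is stable under the connection. Over $\CC$ it is a sub-Hodge structure
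without $(n,0)$-part. Its orthogonal complement for a polarization is therefore stable under the
connection, contains $[\Omega_Y]$, and meets $\mathcal N$ in zero. So $L[\Omega_Y]=0$.
\end{proof}

\begin{lemma}\label{Lem:MUM}
$\int_{\widetilde Y}\Omega_Y\cup\nabla_\omega^n\Omega_Y\neq0$ for ample $\omega$.
\end{lemma}

\begin{proof}
On $\KK$, the derivation $\delta_\omega$ is the restriction of $t\partial_t$. After a finite base
change, choose a projective semistable model of $\widetilde Y_K$ that dominates $\Proj R_A$. By
Proposition~\ref{Prop:form} and Theorem~\ref{Thm:A}, $\Omega_Y$ is a section of its relative log
canonical sheaf. On the strict transform of a component of the special fiber, it is a non-zero
multiple of the volume form of a torus. So it has a non-zero residue at some point stratum.

The limit mixed Hodge structure \cite{Ste} depends only on the log special fiber, which by
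Greenberg approximation is that of a family over a curve. The class of $\Omega_Y$ spans
$\operatorname{Gr}^W_{2n}$, which is a line because $h^{n,0}(\widetilde Y)=1$. The $n$-th power of
the residue of the connection maps this line isomorphically to its dual $W_0$. Hence the integral
is non-zero at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
The first assertions have just been proved. Assume that $\mathsf H$ is closed under the quantum
product and satisfies Poincar\'e duality. By Nakayama's lemma, the classes of degree at most $2k$ in
$\mathsf H\otimes\KK$ are spanned by the derivatives of $1$ of order at most $k$. The inclusion
$\cI_X\subset\cI_Y$ thus gives a horizontal map
\[
 \varphi\colon\mathsf H\otimes\KK\to H^n_{\rm dR}(\widetilde Y/\KK),\qquad\varphi(1)=[\Omega_Y].
\]
Let $\langle\ ,\ \rangle$ be the pullback of the cup product pairing.

A gauge transformation equal to the identity plus terms that raise the cohomological degree brings
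the quantum connection to the form $\delta_H+H\cup$. Horizontal tensors for this connection are
polynomials in the $\log q^\beta$, so those with entries in $\KK$ are constant. In this frame the
pairing is therefore constant, and each $H\cup$ is skew-adjoint. Hence
$\langle a,b\rangle=(-1)^k\chi(ab)$ for $a$ of degree $2k$, where $\chi$ is a linear form on
$\mathsf H$. Put $C=\chi([\mathrm{pt}])$. The gauge transformation fixes $[\mathrm{pt}]$ and the
degree zero part of $1$. So $\langle1,[\mathrm{pt}]\rangle=C$ also in the original frame.

The derivative of $1$ along $H_1,\dots,H_n$ equals
$\big(\int_XH_1\star\cdots\star H_n\big)[\mathrm{pt}]$ plus a combination of derivatives of order
less than $n$. By Griffiths transversality the latter pair to zero with $1$. This proves the
formula for the Yukawa coupling, and $C\neq0$ by Lemma~\ref{Lem:MUM}. Poincar\'e duality in
$\mathsf H$ now shows that $\langle\ ,\ \rangle$ is non-degenerate. So $\varphi$ is injective, which
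means that $\cI_X=\cI_Y$.
\end{proof}

\end{document}
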